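\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,esint}
\usepackage[margin=1.08in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ddc}{dd^c}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}

\begin{document}

\title[Exact asymptotics at log canonical singularities]
{Exact asymptotics of K\"ahler--Einstein potentials and
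K\"ahler--Ricci flows at log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a bounded function, the K\"ahler--Einstein potential
of every projective log canonical pair with ample log canonical class.
In dimension $n$ it is $-\sum_{k=1}^{2n}\log(-\log\dist(\cdot,W_k))$,
where the $W_k$ are explicit unions of log canonical centres.
At an isolated non-klt point, the coefficient of the double logarithm
is $n+1$ plus the dimension of the dual complex.
The same estimates give the short-time singularity type of the maximal
weak twisted K\"ahler--Ricci flow from any K\"ahler current with analytic
singularities on a projective manifold.
They also give two-sided distance estimates for the Tian--Yau metric
when the log canonical class is semiample and ample modulo the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

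The weak K\"ahler--Ricci flow acts on the singularities of a current at
two scales.  It erodes the logarithmic poles, and it leaves in their place
a much milder unbounded term, which carries the geometry of the evolving
metric.  Let $(X,\omega_X)$ be a compact K\"ahler manifold of dimension
$n$ with a smooth volume form $dV_X$, and consider the maximal weak
solution of
\begin{equation}\label{eq:flow}
 (\omega_X+\ddc\varphi_t)^n=e^{\dot\varphi_t}dV_X,
 \qquad \ddc=\frac i\pi\partial\bar\partial .
\end{equation}
Di Nezza--Guedj--Lu identified the milder term for ample simple normal
crossings (SNC) divisors and for isolated homogeneous poles
\cite{DGLa,DGLb}.  Qin computed the logarithmic poles for divisorial data
whose reduced support need not be nef \cite{Qin}.  He showed that the
residual potential has zero Lelong numbers, and left its size
undetermined \cite[Remark~4.4]{Qin}.

In these works the residual potential is modelled on the solution of
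\begin{equation}\label{eq:KE}
 (\omega+\ddc\varphi)^n=e^{\varphi}\mu ,
\end{equation}
where $\mu$ has non-integrable poles.  This is also the K\"ahler--Einstein
equation of a log canonical pair.  Let $(V,\Delta_V)$ be such a pair, with
$V$ normal projective of dimension $n$ and $\Delta_V$ an effective
$\mathbb Q$-divisor, and let $\omega$ be a K\"ahler form on $V$.
A smooth metric on $K_V+\Delta_V$ defines an \emph{adapted measure}
$\mu=|\sigma\wedge\bar\sigma|^{1/m}/\|\sigma\|^{2/m}$, where $\sigma$ is a
local generator of $m(K_V+\Delta_V)$.  Equation \eqref{eq:KE} has a unique
solution of full Monge--Amp\`ere mass \cite{BG14}.  If $K_V+\Delta_V$ is
ample and $\operatorname{Ric}(\mu)=-\omega$, it is the potential of the
K\"ahler--Einstein metric.  Through normalization, this includes all
stable varieties.

\begin{question}\label{q:main}
What is the solution of \eqref{eq:KE}, up to a bounded function?
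\end{question}

We answer Question~\ref{q:main} for every such pair, and we deduce the
corresponding formula for the flow.

\subsection*{Main results}
Let $\pi:Y\to V$ be a log resolution and write
$K_Y+\Delta=\pi^*(K_V+\Delta_V)$.  A \emph{log canonical centre} is the
image $Z$ of a component of an intersection of divisors of coefficient one
in $\Delta$.  Let $d(Z)$ be the largest number of divisors in such an
intersection.  It does not depend on the resolution, since it is the
largest rational rank of a valuation of log discrepancy zero with centre
$Z$.  Put
\[
 \kappa(Z)=\codim_VZ+d(Z),\qquad
 W_k=\bigcup_{\kappa(Z)\ge k}Z\qquad(1\le k\le2n).
\]
Thus $W_1$ is the non-klt locus.  Measure distances in a projective
embedding, scaled to have diameter at most $1/3$.  Set
$L_k=-\log\dist(\cdot,W_k)$, with $L_k=1$ if $W_k$ is empty.

\begin{theorem}\label{thm:main}
For every projective log canonical pair $(V,\Delta_V)$, every K\"ahler form
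$\omega$ and every adapted measure $\mu$, the full-mass solution of
\eqref{eq:KE} satisfies
\begin{equation}\label{eq:main}
 \varphi=-\sum_{k=1}^{2n}\log L_k+O(1)\qquad\text{on }V .
\end{equation}
In particular, near an isolated point $x$ of the non-klt locus,
\[
 \varphi=-\bigl(n+d(x)\bigr)\log\bigl(-\log\dist(\cdot,x)\bigr)+O(1).
\]
\end{theorem}

Equivalently, the volume form of the metric is comparable to
$\mu/(L_1\cdots L_{2n})$.  For a reduced SNC divisor, \eqref{eq:main} is
the Poincar\'e potential.  At complex hyperbolic and Hilbert modular cusps
it gives the classical coefficients $n+1$ and $2n$.  In general the centres
may be singular and nested, and no model metric is available.

To state the parabolic result, let $X$ be projective and let $\varphi_0$
have analytic singularities, in the sense of \cite[Definition~1.1]{DGLa}.
Take the normalized blow-up of the ideal of $\varphi_0$, with its reduced
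polar divisor, and let $(V,D_V)$ be the log canonical modification of this
pair.  Its construction is recalled in Section~\ref{sec:flow}.  Let
$\ell_\Theta$ be the logarithm of the norm of the canonical section of the
$\mathbb Q$-Cartier divisor $\Theta=K_{V/X}+D_V$.

\begin{theorem}\label{thm:flow}
Suppose that $X$ is projective and that $\omega_X+\ddc\varphi_0$ is a
K\"ahler current with analytic singularities.  There is $T>0$ such that
the maximal weak solution of \eqref{eq:flow} satisfies
\begin{equation}\label{eq:flow-main}
 \varphi_t=\varphi_0-2t\,\ell_\Theta-t\sum_{k=1}^{2n}\log L_k+O(1),
\end{equation}
uniformly for $0<t\le T$, where the $L_k$ are those of $(V,D_V)$.
\end{theorem}

For example, let $\varphi_0=\log|f|$ modulo a smooth function near
$0\in\CC^n$, where $f$ is homogeneous of degree $n\ge3$ with an isolated
critical point.  Then, near $0$,
\[
 \varphi_t=(1-2t)\log|f|-2t\log(-\log|f|)-nt\log(-\log|z|)+O(1).
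\]
Corollary~\ref{cor:Hirz} gives the analogous formula for Qin's
counterexamples on Hirzebruch surfaces.

Because \eqref{eq:main} has only a bounded error, it controls the geometry
at infinity.  Let $D$ be a reduced SNC divisor on a projective manifold
$Y$.  Assume that $K_Y+D$ is semiample and big, and that the exceptional
locus of the associated birational morphism $\pi:Y\to V$ lies in $D$.
Then $(V,\pi_*D)$ is log canonical, and its K\"ahler--Einstein metric is
the metric of Tian--Yau \cite{TY87} on $M=Y\setminus D$.  Denote its
distance by $d_{\rm KE}$, and put
\[
 \xi=(\log L_1,\ldots,\log L_{2n}).
\]

\begin{theorem}\label{thm:geometry}
The metric on $M$ is complete, and there is $C>0$ such that:
\begin{enumerate}
\item $|\xi(p)-\xi(q)|\le C\,(1+d_{\rm KE}(p,q))$ for all $p,q\in M$;
\item the preimage under $\xi$ of any unit ball of $\mathbb R^{2n}$ is
covered by $C$ geodesic balls of radius~$2$;
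\item for a fixed base point $p_0$ and all $p\in M$,
\[
 C^{-1}\log L_1(p)-C\le d_{\rm KE}(p_0,p)\le C\log L_1(p)+C .
\]
\end{enumerate}
\end{theorem}

\subsection*{Relation to prior work and proof strategy}
The reduced SNC case of Theorem~\ref{thm:main} is due to Kobayashi and
Tian--Yau \cite{Kob84,TY87}.  For general pairs, Guenancia--Wu studied the
potential on the SNC locus \cite{GW16}.  On stable varieties,
Song--Sturm--Wang showed that it tends to $-\infty$ at the non-klt locus
\cite{SSW}.  Di Nezza--Guedj--Guenancia proved a lower bound
$-(n+\nu+\varepsilon)\log(-\log|s|)-C_\varepsilon$, where $s$ vanishes on
the non-klt locus and $\nu$ is the largest number of coefficient-one
divisors that meet \cite{DGG23}.  Datar--Fu--Song obtained a bound of this
kind at isolated singularities, with precise asymptotics when a model
metric exists \cite{DFS23}; see also \cite{FHJ}.  We also recall, but have
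not been able to consult, a preprint of R.~Tang that refines the lower
bound by iterated logarithms and gives upper bounds under conditions on the
resolution.  To our knowledge, no matching upper bound was known for
general log canonical singularities, even isolated ones.  The quantitative
assertions of Theorem~\ref{thm:geometry} use both bounds, with no loss of
$\varepsilon$.

For the lower bound, we cut $Y$ into pieces of bounded size for a
Poincar\'e metric.  Abhyankar's inequality bounds their capacities from
below, and Ko\l odziej's method \cite{Kol98} gives bounded subsolutions on
them, which we glue.  The use of Skoda's estimate in logarithmic charts is
in the spirit of Y.~Li's work on Calabi--Yau degenerations \cite{Li24}.

For the upper bound, we start from a point where $\varphi$ exceeds the
predicted value, and move this excess to a region carrying enough of $\mu$
to contradict the equation.  The main tool is a Harnack inequality along
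the fibres of $\pi$, uniform over all fibres, including the degenerate
ones.  It plays the role of Izumi's theorem \cite{BFJ14} at a finite
scale.  We apply it once for each centre in a nested chain.  Koll\'ar's
connectedness theorem \cite{Kol13} ensures that the process ends on a
stratum of the correct dimension.

Sections~\ref{sec:lower} and~\ref{sec:upper} prove the two bounds.
Sections~\ref{sec:flow} and~\ref{sec:geometry} prove
Theorems~\ref{thm:flow} and~\ref{thm:geometry}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
Constants $C,c>0$ depend only on the fixed data, and $f\simeq g$ means
$cg\le f\le Cg$.  Our normalization gives $\ddc\log|z_1|=[z_1=0]$.

We work in a setting slightly wider than that of Theorem~\ref{thm:main}.
Let $\pi:Y\to V$ be a birational morphism from a projective manifold to a
normal projective variety.  Let $\Delta=\sum a_iD_i$ have SNC support and
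real coefficients $a_i\le1$, and let
\[
 \mu\simeq\prod_i|s_{D_i}|^{-2a_i}\,dV_Y .
\]
Fix projective embeddings of $V$ and $Y$, with Fubini--Study forms $\FS$
and $\omega_Y$.  A smooth closed $(1,1)$-form $\omega$ on $Y$ is
\emph{admissible} if $\omega\simeq\pi^*\FS$.  We fix such a form, and we
identify functions on $V$ with their pullbacks.

Fix finitely many charts $\{|z_j|<2\}$ of $Y$, with algebraic coordinates,
such that the polydiscs $\{|z_j|<1/e\}$ cover $Y$ and each $D_i$ meeting a
chart is a coordinate hyperplane in it.  We write $s_j=-\log|z_j|$.

For a closed algebraic set $W\subsetneq V$, choose forms $g_l$ of one
degree that cut out $W$, with $\sum\|g_l\|^2\le1$, and put
\[
 L_W=C_0-\tfrac12\log\sum\|g_l\|^2 .
\]
Here $C_0\ge1$ is a large constant.  The function $e^{-L_W}$ is Lipschitz,
and $\ddc L_W\le C\omega$ with $C$ independent of $C_0$.  By the
\L ojasiewicz inequality, $L_W\simeq-\log\dist(\cdot,W)$ if $W$ is
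nonempty.  In particular $L_{W'}\le CL_W$ when $W'\subset W$.

\subsection{Strata and the connectedness condition}
A \emph{stratum} is $Y$ itself, or a component of an intersection of
divisors $D_i$ with $a_i=1$.  For a stratum $S$ and a point $x\in V$, put
\[
 \kappa(S)=\codim_YS+\codim_V\pi(S),\qquad
 \kappa(x)=\max\{\kappa(S):x\in\pi(S)\}.
\]
Let $W_k=\{x:\kappa(x)\ge k\}$.  For a log resolution of a log canonical
pair, these are the sets of the introduction.  From now on $L_k=L_{W_k}$,
which changes $\log L_k$ only by a bounded function.  Set
\[
 \psi=-\sum_{k=1}^{2n}\log L_k,\qquad
 \psi_R=-\sum_{k=1}^{2n}\log\min\{L_k,R\}\quad(R\ge1).
\]
Since $e^{-L_k}$ is Lipschitz,
\begin{equation}\label{eq:stable}
 \min\{L_k(y),R\}\simeq\min\{L_k(y'),R\}
 \qquad\text{if }\dist(y,y')\le e^{-R/4}.
\end{equation}

The upper bound uses the following condition on $(Y,\Delta,\pi)$.
\begin{itemize}
\item[(H)] For every stratum $S$ and every $x\in V$, each connected
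component of $S\cap\pi^{-1}(x)$ meets a stratum $S'\subset S$ with
$\kappa(S')=\kappa(x)$.
\end{itemize}

\begin{lemma}\label{lem:H}
Every projective log canonical pair has a log resolution on which the
crepant pullback $\Delta$ satisfies \textup{(H)}.
\end{lemma}

\begin{proof}
Let $g:(V',\Delta')\to(V,\Delta_V)$ be a crepant dlt modification
\cite[Theorem~1.34]{Kol13}, and define its strata as above.  We use
\cite[Theorem~4.40]{Kol13}: if a dlt pair is proper over a base, with
relatively $\mathbb Q$-linearly trivial log canonical class, then the
strata that are minimal among those meeting a given connected fibre are
$\PP^1$-linked.  In particular they have the same dimension and the same
image.

Fix $x$, and consider pairs $(S,F)$ with $S$ a stratum of $V'$ and $F$ a
connected component of $S\cap g^{-1}(x)$.  Call a pair minimal if no
smaller stratum meets $F$.  Pass to an \'etale neighbourhood of $x$ over
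which the Stein factorization of each $S\to V$ splits into components with
one point over $x$.  The pairs then correspond to the strata meeting the
fibre, and the minimal pairs to the minimal strata.  Hence $\kappa(S)$ is
the same for all minimal pairs.  Every pair contains a minimal one, and
$\kappa$ increases on passing to a smaller stratum.  The common value is
therefore $\kappa(x)$, which proves (H) on $V'$.

Choose a log resolution $Y\to V'$ that is an isomorphism over the SNC locus
\cite[Theorem~10.45]{Kol13}.  Its strata correspond bijectively and
birationally to those of $V'$.  The latter are normal, so these birational
morphisms have connected fibres, and (H) passes to $Y$.
\end{proof}

\subsection{Capacity and comparison}
Write $\MA(u)$ for the non-pluripolar product $(\omega+\ddc u)^n$, and $\E$
for the $\omega$-psh functions of full mass.  Let
\[
 \Capa(K)=\sup\{\MA(u)(K):u\in\PSH(Y,\omega),\ -1\le u\le0\}.
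\]
The following facts are standard \cite{BEGZ10,EGZ09,GZbook}.  If
$v\in\E$ and $u\in\PSH(Y,\omega)$, then
\begin{equation}\label{eq:comparison}
 \MA(u)(\{v<u\})\le\MA(v)(\{v<u\}).
\end{equation}
Consequently, for $v\in\E$, $s>0$ and $0<t\le1$,
\begin{equation}\label{eq:degiorgi}
 t^n\Capa(\{v<-s-t\})\le\MA(v)(\{v<-s\}).
\end{equation}
Moreover $\int_K\omega^n\le C\Capa(K)^2$, and $\Capa(\{v<-s\})\le C/s$ when
$\sup v=0$.

\section{The lower bound}\label{sec:lower}

Condition (H) is not used in this section.

\begin{theorem}\label{thm:sub}
There is $u\in\PSH(Y,\omega)$ with $u=\psi+O(1)$ and $\MA(u)\ge e^u\mu$.
\end{theorem}

Consider one of the fixed charts, in which the divisors of coefficient one
are $\{z_1=0\},\ldots,\{z_d=0\}$.  A \emph{box} is a set
\[
 B=\{R_j\le s_j<2R_j\text{ for }j\le d,\quad s_j\ge1\text{ for }j>d\},
 \qquad R_j\in\{1,2,4,\ldots\}.
\]
Relabel so that $R_1\ge\cdots\ge R_d$.  Let $S_j$ be the stratum given in
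the chart by $z_1=\cdots=z_j=0$, and let $c_j=\codim_V\pi(S_j)$, with
$c_0=0$.  Put
\[
 a_B=\prod_{j=1}^dR_j^{-(c_j-c_{j-1})},\qquad
 \lambda_B=\frac{\mu|_B}{\mu(B)} .
\]
Note that $\mu(B)\simeq R_1\cdots R_d$.

\begin{lemma}\label{lem:box}
For every box $B$ and every Borel set $K$,
$\lambda_B(K)\le C\bigl(\Capa(K)/a_B\bigr)^4$.
\end{lemma}

\begin{proof}
There are finitely many charts and orderings, so we may fix both.  Put
$R_j=1$ for $j>d$.  For a large constant $\Lambda$, set
\[
 \tau_j=\Lambda^{n+1-j}R_j,\qquad
 \mathcal A=\{|s_j-\tau_j|\le1\text{ for all }j\}.
\]

\textit{Step 1. The capacity of $\mathcal A$ is at least $ca_B$.}
For a nonzero germ $f$ at the origin of the chart, let
$\nu(f)\in\mathbb N^n$ be the lexicographically smallest exponent in its
Taylor series.  If $f|_{S_j}\not\equiv0$, the first $j$ entries of $\nu(f)$
vanish.  The remaining entries define a valuation of rational rank
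$\dim S_j$ on $\CC(S_j)$.  By Abhyankar's inequality, its restriction to
$\CC(\pi(S_j))$ has rational rank $n-c_j$.

Take affine coordinates $x$ centred at $\pi(0)$.  By the preceding
paragraph, we can successively choose polynomials $f_n,\ldots,f_1$ in $x$
such that the vectors $\nu_m=\nu(f_m)$ are linearly independent, and the
first $j$ entries of $\nu_m$ vanish whenever $m>c_j$.  Normalize their
leading coefficients to be one.  The numbers
$\rho_m=\langle\nu_m,\tau\rangle\ge1$ satisfy
$\rho_1\cdots\rho_n\le C/a_B$.

By the definition of $\nu$, the function $f_m/z^{\nu_m}-1$ is bounded by
$C\sum_j|z_j|\prod_{i>j}|z_i|^{-C}$.  Since $\tau_j\ge\Lambda\tau_{j+1}$,
it tends to zero on $\{|s_j-\tau_j|\le2\}$ as $\Lambda\to\infty$,
uniformly in $B$.  In logarithmic coordinates, $f=(f_1,\ldots,f_n)$ is thus
a small perturbation of a fixed linear isomorphism.  Fix $\Lambda$ so large
that $f$ is locally biholomorphic on $\mathcal A$, that $f(\mathcal A)$
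contains the torus $\{\log|w_m|=-\rho_m\}$, and that $|x|<1$ on
$\mathcal A$.

Let $e$ bound the degrees of the $f_m$.  The functions
\[
 u_m=\max\{\log|f_m|,\ e\log^+|x|-\rho_m\}-\tfrac e2\log(1+|x|^2)
\]
are $e\FS$-psh on $V$, with $|u_m|\le C\rho_m$.  Near $\mathcal A$ we have
$e\FS+\ddc u_m=\ddc\max\{\log|f_m|,-\rho_m\}$.  The product of these $n$
currents has mass at least one on $\mathcal A$.  Testing the capacity with
a small fixed multiple of $\sum_mu_m/\rho_m$ gives
$\Capa(\mathcal A)\ge ca_B$.

\smallskip
\textit{Step 2. Comparison of $K$ with $\mathcal A$.}
Let $h\le0$ be $\omega$-psh with $\sup_{\mathcal A}h\ge-2$.  Add a local
potential of $\omega$, and substitute $z_j=e^{-R_j\zeta_j}$ for $j\le d$.
We obtain a psh function on the fixed connected domain
$\{\operatorname{Re}\zeta_j>0\ (j\le d),\ |z_j|<1\ (j>d)\}$.  It is at most
$C$ everywhere, and at least $-C$ at some point of a fixed compact set.
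The uniform Skoda theorem \cite[Theorem~2.50]{GZbook} applies to this
compact family.  Since the density of $\mu$ in the variables $z_j$, $j>d$,
belongs to $L^p$ for some $p>1$, we obtain
\begin{equation}\label{eq:skoda}
 \int e^{-\alpha h}\,d\lambda_B\le C_1
\end{equation}
with $\alpha,C_1$ independent of $B$ and $h$.

We may assume that $K$ is compact and $\lambda_B(K)>0$.  Put
$H=2+\alpha^{-1}\log(C_1/\lambda_B(K))$.  Let $h$ be the regularized
envelope of the $\omega$-psh functions that are at most $0$ on $Y$ and at
most $-H$ on $K$.  Then $-H\le h\le0$, $h=-H$ almost everywhere on $K$, and
$\MA(h)=0$ on $\{h<0\}\setminus K$.  Inequality \eqref{eq:skoda} fails for
$h$, so $h<-2$ on $\mathcal A$.  By Step~1 and \eqref{eq:degiorgi},
\[
 ca_B\le\MA(h)(\{h<-1\})\le\MA(h)(K)\le H^n\Capa(K).
\]
Finally $H^n\le C\lambda_B(K)^{-1/4}$.
\end{proof}

Fix a radius $\varrho\ge1$, on which constants may depend.  For
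$m\in\mathbb R^{2n}$, define the \emph{cell} $Q_m=\{|\xi-m|<\varrho\}$.
For a box $B$ meeting $Q_m$, put
\[
 k_j=\kappa(S_j)=c_j+j,\qquad \gamma_B=\prod_{j=1}^dR_je^{-m_{k_j}} .
\]
On $B$ we have $L_k\ge cR_j$ for $k\le k_j$, and
$k_j-k_{j-1}=1+c_j-c_{j-1}$.  Therefore
\begin{equation}\label{eq:density}
 e^\psi\mu\le C\gamma_Ba_B\lambda_B\qquad\text{on }B\cap Q_m .
\end{equation}
Each factor of $\gamma_B$ is at most $C$ and ranges over a geometric
progression.  Summing over the boxes that meet $Q_m$ thus gives
\begin{equation}\label{eq:sum}
 \sum_B\gamma_B^{1/2n}\le C .
\end{equation}

\begin{lemma}\label{lem:cell}
Let $E\subset Q_m$ be Borel, and let $\sigma>0$ satisfy
$\gamma_B\lambda_B(E)\le\sigma$ for all boxes meeting $Q_m$.  There is
$h\in\PSH(Y,\omega)$ with $-1\le h\le0$ and
$\MA(h)\ge c\,\sigma^{-1/2}e^\psi\mu|_E$.
\end{lemma}

\begin{proof}
Fix a box with $\lambda_B(E)>0$.  Write $a=a_B\le1$ and
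$\nu_B=a\,\lambda_B(E)^{-1/2}\lambda_B|_E$.  Lemma~\ref{lem:box} gives
\[
 \nu_B(K)\le a\,\lambda_B(K)^{1/2}\le C\min\{a,\Capa(K)^2/a\}.
\]
For a small fixed $\varepsilon>0$, solve
$\MA(v)=\varepsilon\nu_B+b\,\omega^n$ with $v\in\E$ and $\sup v=0$
\cite{BEGZ10}; here $b\in[0,1]$ adjusts the mass.  Put
$f(s)=\Capa(\{v<-s\})$.  By \eqref{eq:degiorgi}, $f(s+t)\le f(s)/2$ when
\[
 t^n=C\varepsilon\min\{a/f(s),f(s)/a\}+Cf(s),
\]
provided $t\le1$.  This proviso holds for all $s\ge s_0$, with $s_0$
independent of $B$.  Iterate from $s_0$.  The values of $f$ at least halve
at each step, so the sum of the step lengths is bounded independently of
$a$.  Hence $v\ge-C$.  The function $h_B=v/C$ takes values in $[-1,0]$ and
satisfies $\MA(h_B)\ge c\nu_B$.

By \eqref{eq:sum}, $h=c\sum_B\gamma_B^{1/2n}h_B$ is $\omega$-psh with values
in $[-1,0]$, and
\[
 \MA(h)\ge c\sum_B\gamma_B^{1/2}\nu_B
 \ge c\,\sigma^{-1/2}\sum_B\gamma_Ba_B\lambda_B|_E .
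\]
We conclude by \eqref{eq:density}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Take $\varrho=2\sqrt n$ and $\delta=1/(8\sqrt n)$.  For
$m\in\mathbb Z^{2n}$, let $h_m$ be given by Lemma~\ref{lem:cell} with
$E=Q_m$ and $\sigma=C$.  Define
\[
 u_m=\psi-\delta|\xi-m|^2+\delta h_m\qquad\text{on }Q_m .
\]
The function $F(x)=-x-\delta(x-m_k)^2$ satisfies $-2\le F'\le F''\le0$ for
$|x-m_k|<\varrho$.  Hence
\[
 \ddc F(\log L_k)=F'\frac{\ddc L_k}{L_k}
 +(F''-F')\frac{dL_k\wedge d^cL_k}{L_k^2}\ge-\frac C{C_0}\,\omega .
\]
For $C_0$ large, it follows that
$\omega+\ddc u_m\ge\delta(\omega+\ddc h_m)$.  Thus
$\MA(u_m)\ge ce^\psi\mu$ on $Q_m$.

At every point with $\psi>-\infty$, some $m'$ satisfies
$|\xi-m'|^2\le n/2$, and so $u_{m'}\ge\psi-3n\delta/2$.  Near
$\partial Q_m$ we have $u_m\le\psi-3n\delta$.  Therefore
$u(y)=\max\{u_m(y):y\in Q_m\}$ is locally a finite maximum of $\omega$-psh
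functions.  It satisfies $u=\psi+O(1)$ and $\MA(u)\ge ce^\psi\mu$.  Being
bounded above, it extends across $\pi^{-1}(W_1)$.  Subtracting a constant
completes the proof.
\end{proof}

\section{The upper bound}\label{sec:upper}

The elliptic and parabolic upper bounds both follow from the next
statement, in which no equation appears.

\begin{proposition}\label{prop:localize}
Assume \textup{(H)} and fix $T>0$.  There is $C>0$ with the following
property.  Let $R_0\ge1$, $0\le t\le T$ and $v\in\PSH(Y,\omega)$, with
$\sup_Y(v-t\psi_{R_0})=0$.  Then there are a Borel set $G\subset Y$ and
numbers $\Psi\le0$ and $a>0$ such that:
\begin{enumerate}
\item $v\ge t\Psi-C$ on $G$, and $e^\Psi\mu(G)\ge a/C$;
\item if $w\in\PSH(Y,\omega)$, $0\le s\le T$ and $H\ge1$ satisfy
$w\le s\psi_{R_0}$ on $Y$ and $w\ge s\Psi-H$ on $G$, then
$\MA(w)(G)\le CH^na$.
\end{enumerate}
\end{proposition}

\subsection{A Harnack inequality along the fibres}
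On a degenerating variety, quasi-psh functions need not stay close to a
single constant.  They do stay close to a bounded number of constants.

\begin{lemma}\label{lem:cluster}
Let $F\subset Y$ be a closed algebraic set whose irreducible components have
total degree at most $e$.  Let $h$ be a bounded function on $F$ that is
$\omega_Y$-psh on the regular part of each component.  There is a set
$\Sigma\subset\mathbb R$ with at most $e$ elements such that, for every
$y\in F$ and $0<r<1/2$, some $y'\in F\cap B(y,r)$ satisfies
\[
 \dist(h(y'),\Sigma)\le C\log(1/r).
\]
The constant depends only on $e$ and the embedding of $Y$.
\end{lemma}

\begin{proof}
We may assume that $F$ is irreducible, of degree $e$ and dimension $l\ge1$.
By compactness of the Chow variety, there is a linear projection
$\varpi:F\to\PP^l$ whose centre is at distance at least $c$ from $F$.  On
$F$ we have $\omega_Y=\varpi^*\omega_{\PP^l}+\ddc g$ with $|g|\le C$.

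For $w$ off the branch locus, let $H_k(w)$ be the sum of the $k$ largest
values of $h+g$ on $\varpi^{-1}(w)$.  This function is
$k\omega_{\PP^l}$-psh and bounded, so it extends to $\PP^l$.  Put $H_0=0$
and $\Sigma=\{\sup H_k-\sup H_{k-1}:1\le k\le e\}$.  By the uniform Skoda
theorem, the ball of radius $\rho<1/2$ about $\varpi(y)$ contains a point
$w$ off the branch locus with
\[
 H_k(w)\ge\sup H_k-C\log(1/\rho)\qquad(1\le k\le e).
\]
Every value of $h$ on $\varpi^{-1}(w)$ then lies within $C\log(1/\rho)$ of
$\Sigma$.

It remains to find a point of this fibre close to $y$.  Work in an affine
chart, and let $f$ be a linear form of norm one.  The values of $f$ on
$\varpi^{-1}(w)$ are the roots of a monic polynomial whose coefficients are
uniformly bounded holomorphic functions of $w$.  Hence
$\prod_{y'\in\varpi^{-1}(w)}|f(y)-f(y')|\le C\rho$.  We can choose $f$ with
$|f(y)-f(y')|\ge c|y-y'|$ for these $e$ points.  One of them is thus within
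$C\rho^{1/e}$ of $y$, and we take $\rho=cr^e$.
\end{proof}

For a function $u$ on a stratum $S$, write
$M_u(y,s)=\sup_{S\cap B(y,e^{-s})}u$.

\begin{lemma}\label{lem:harnack}
For every $A\ge1$ there is $A'\ge1$ with the following property.  Let
$R\ge A'$, let $F$ be a connected component of a fibre of $\pi|_S$, and let
$u\in\PSH(S,\omega+A\omega_Y/R)$.  Suppose that $M_u(\cdot,R/4)\le0$ on $F$
and that $M_u(\cdot,R/2)\ge-A$ at some point of $F$.  Then there is
$u'\in\PSH(S,\omega+A'\omega_Y/R)$ with
\[
 u'\le M_u(\cdot,R)\quad\text{on }S,\qquad u'\ge-A'\quad\text{on }F.
\]
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $A$, and $R$ is large in
terms of $A$.

\textit{Step 1. Regularization.}
For each $b\ge A$ we construct $u_b\in\PSH(S,\omega+Cb\,\omega_Y/R)$ such
that $u_b\le M_u(\cdot,R)$ and
\begin{equation}\label{eq:regularization}
 u_b(y)\ge-3b\qquad\text{whenever }M_u(y,R)\le0\text{ and }M_u(y,3R)\ge-b .
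\end{equation}
We follow Kiselman and Demailly \cite{Kis78,Dem92}.  In a chart $U_\alpha$
of $S$, let $g_\alpha$ be a potential of $\omega+A\omega_Y/R$, and put
\[
 m_\alpha(z,s)=\sup_{|\zeta|\le e^{-s}}(u+g_\alpha)(z+\zeta)-g_\alpha(z),
 \qquad
 u_\alpha(z)=\inf_{s>2R}\Bigl(m_\alpha(z,s)+\frac{6b}R(s-2R)\Bigr).
\]
The function $m_\alpha$ is convex in $s$.  By Kiselman's minimum principle,
$u_\alpha+g_\alpha$ is psh.  Coordinate balls in different charts are
comparable, so $u_\alpha\le u_\beta+C_1b/R$ on overlaps.  Choose smooth
functions $-1\le\chi_\alpha\le0$, equal to $-1$ near $\partial U_\alpha$,
whose zero sets cover $S$.  Then
\[
 u_b=\max_\alpha\bigl(u_\alpha+2C_1b\chi_\alpha/R\bigr)-1
\]
has the required positivity and upper bound.  Under the assumptions in
\eqref{eq:regularization}, we have $m_\alpha(y,3R/2)\le1$ and
$m_\alpha(y,2R)\ge-b-1$.  By convexity, the slope of $m_\alpha(y,\cdot)$
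beyond $2R$ is at least $-6b/R$.  Thus $u_\alpha(y)\ge-b-1$, which proves
\eqref{eq:regularization}.

\smallskip
\textit{Step 2. Slow variation.}
For $y\in F$, put $\beta(y)=1-M_u(y,R/2)\ge1$.  Let
$y'\in B(y,e^{-R})$.  Then $m_\alpha(y',R/3)\le1$ and
$m_\alpha(y',2R/5)\ge-\beta(y)$.  Convexity gives
\begin{equation}\label{eq:three-circles}
 -C_2\beta(y)\le M_u(y',3R)\le M_u(y',R)\le1-\beta(y),
\end{equation}
with $C_2\ge1$.  In particular $\beta(y')\le C\beta(y)$ if also $y'\in F$.

\smallskip
\textit{Step 3. The function $\beta$ is bounded.}
The total degrees of the fibres of $\pi|_S$ are bounded by some integer $e$.
Suppose that $y_0,\ldots,y_e\in F$ satisfy $\beta(y_{j+1})\ge H\beta(y_j)$,
with $H>1$.  Put
\[
 b_j=C_2A\beta(y_j),\qquad J=\frac{H-1}{C_2A},\qquad
 h=\sum_{j=0}^e\max\{u_{b_j}/b_j,-J\}.
\]
Consider the ball $B(y_l,e^{-R})$.  By \eqref{eq:regularization} and
\eqref{eq:three-circles}, the $j$-th summand lies in $[-3,0]$ there if
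$j\ge l$, and it equals $-J$ if $j<l$.  Hence $|h+lJ|\le C$ on this ball.

Since $\omega$ vanishes on $F$, the function $cRh$ is $\omega_Y$-psh on $F$.
Apply Lemma~\ref{lem:cluster} to it with $r=e^{-R}$.  The $e+1$ numbers
$0,-J,\ldots,-eJ$ then lie within $C$ of a set with at most $e$ elements.
Therefore $J\le C$, that is, $H\le CA$.

Because $F$ is connected, Step~2 shows that the gaps in the range of
$\log\beta$ have bounded length.  If this range had diameter larger than
$e\log(C_3A)$, with $C_3$ large, we could choose points $y_j$ violating the
bound on $H$.  Thus
$\sup_F\beta\le(C_3A)^e\inf_F\beta\le(C_3A)^e(1+A)$.  We take $u'=u_b$ with
$b=C_2A\sup_F\beta$.
\end{proof}

\subsection{Monge--Amp\`ere mass near a flag}
Let $Y=S_0\supset S_1\supset\cdots\supset S_r$ be strata, with $r\ge1$.  Put
$Z_j=\pi(S_j)$ and $c_j=\codim_VZ_j$.  Let $R_1\ge\cdots\ge R_r\ge R_*$,
where $R_*$ is a large constant, and set
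\begin{equation}\label{eq:tube}
 \T_\varepsilon=\{L_{Z_j}\ge\varepsilon R_j\text{ for }1\le j\le r\},
 \qquad a=\prod_{j=1}^rR_j^{-(c_j-c_{j-1})}.
\end{equation}

\begin{lemma}\label{lem:tube}
If $w\in\PSH(Y,\omega)$, $w\le0$ on $\T_{1/10}$ and $H\ge1$, then
\[
 \MA(w)\bigl(\T_{1/5}\cap\{w>-H\}\bigr)\le CH^na .
\]
\end{lemma}

\begin{proof}
Let $\chi=\max_j(-L_{Z_j}/R_j)$, so that
$\T_\varepsilon=\{\chi\le-\varepsilon\}$.  Define
$w'=\max\{w,-H,H(20\chi+3)\}$ on $\T_{1/10}$, and $w'=H(20\chi+3)$
elsewhere.  This function is $CH\omega$-psh, it satisfies $|w'|\le3H$, and
it equals $w$ on $\T_{1/5}\cap\{w>-H\}$.  By plurifine locality, it suffices
to show that $\Capa(\T_{1/5})\le Ca$.

Choose forms $f_1,\ldots,f_{n+1}$ of one large degree.  For
$c_{j-1}<m\le c_j$, take $f_m$ general in the ideal of $Z_j$, and for
$m>c_r$, take it general.  Inductively, the components of
$\{f_1=\cdots=f_{m-1}=0\}$ have codimension $m-1$ in $V$, so none of them
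lies in $Z_j$ when $m\le c_j$.  The forms therefore define a finite morphism
$f:V\to\PP^n$.

Let $u$ be $\omega$-psh with $-1\le u\le0$.  After dividing by a constant
and adding a fixed smooth function, $u$ becomes $f^*\omega_{\PP^n}$-psh.
Its sum over the sheets of $f$ is a uniformly bounded
$(\deg f)\omega_{\PP^n}$-psh function, whose Monge--Amp\`ere measure
dominates $cf_*\MA(u)$.  Thus $\Capa(\T_{1/5})$ is at most $C$ times the
capacity of the image of $\T_{1/5}$ in $\PP^n$.

This image lies in at most $n+1$ polydiscs in the standard affine charts.
Their $m$-th radius is $e^{-cR_j}$ for $c_{j-1}<m\le c_j$, and their other
radii are one.  The Bedford--Taylor capacity of a polydisc of radii
$e^{-\rho_m}$ in the unit polydisc is $\prod\rho_m^{-1}$.  After a fixed
dilation this gives the bound $Ca$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Proposition~\ref{prop:localize}]
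\textit{Step 1. Descent through the strata.}
We construct strata $Y=S_0\supsetneq S_1\supsetneq\cdots$, scales
$R_0\ge R_1\ge\cdots$, points $q_j\in S_j$ and functions
$v_j\in\PSH(S_j,\omega+C\omega_Y/R_j)$.  With $k_j=\kappa(S_j)$ and
\[
 \psi^{(j)}=-\sum_{i=1}^j(k_i-k_{i-1})\log R_i
 -\sum_{k>k_j}\log\min\{L_k,R_j\},
\]
they will satisfy
\begin{equation}\label{eq:induction}
 v_j\le t\psi^{(j)}+C\quad\text{on }S_j,\qquad
 v_j(q_j)\ge t\psi^{(j)}(q_j)-C .
\end{equation}
There are at most $n$ steps, so the constants may increase at each of them.
We begin with $v_0=v$ and a point $q_0$ at which $v-t\psi_{R_0}\ge-1$.

Given the data at stage $j$, put $R'=\min\{L_{k_j+1}(q_j),R_j\}$.  We stop
if $k_j=2n$, or if $R'$ is below a large constant.  Otherwise, the
\L ojasiewicz inequality on $S_j$ gives a point
$p\in S_j\cap\pi^{-1}(W_{k_j+1})$ with $\dist(p,q_j)\le e^{-cR'}$, where
$c\le1$.  Set $R_{j+1}=cR'$, and let $F$ be the connected component of
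$S_j\cap\pi^{-1}(\pi(p))$ through $p$.

The functions $L_k$ are constant on $F$, and $L_k\le CL_{k_j+1}$ for
$k>k_j$.  If $y$ is within $e^{-R_{j+1}/4}$ of $F$ and $k>k_j$, then
\eqref{eq:stable} gives
\begin{equation}\label{eq:scales}
 \min\{L_k(y),R_{j+1}\}\simeq\min\{L_k(q_j),R_{j+1}\}
 \simeq\min\{L_k(q_j),R_j\}.
\end{equation}
Hence $v_j\le t\psi^{(j)}(q_j)+C$ at these points of $S_j$.  Apply
Lemma~\ref{lem:harnack} to $v_j-t\psi^{(j)}(q_j)-C$ with $R=R_{j+1}$, and
add the constant back.  We obtain
$v'\in\PSH(S_j,\omega+C\omega_Y/R_{j+1})$ with
\begin{equation}\label{eq:step}
 v'\le M_{v_j}(\cdot,R_{j+1})\quad\text{on }S_j,\qquad
 v'\ge t\psi^{(j)}(q_j)-C\quad\text{on }F .
\end{equation}
By (H), $F$ contains a point $q_{j+1}$ of a stratum $S_{j+1}\subset S_j$
with $\kappa(S_{j+1})=\kappa(\pi(p))>k_j$.  Let $v_{j+1}=v'|_{S_{j+1}}$.
The first inequality in \eqref{eq:induction} at stage $j+1$ follows from
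\eqref{eq:step} and \eqref{eq:stable}, because $L_k=+\infty$ on $S_{j+1}$
for $k\le k_{j+1}$.  The second follows from \eqref{eq:step} and
\eqref{eq:scales} at $y=q_{j+1}$.

\smallskip
\textit{Step 2. Return to $Y$.}
Suppose that the process stops at stage $r$.  Put
\[
 \Psi=-\sum_{j=1}^r(k_j-k_{j-1})\log R_j ,
\]
and define $a$ and $\T_\varepsilon$ by \eqref{eq:tube}.  If $r=0$, these
mean $\Psi=0$, $a=1$ and $\T_\varepsilon=Y$.  The stopping thresholds can be
chosen so that $R_j\ge R_*$ for $1\le j\le r$.  Since $Z_j\subset W_{k_j}$
and $R_j\le R_0$,
\begin{equation}\label{eq:on-tube}
 \psi_{R_0}\le\Psi+C\qquad\text{on }\T_{1/10}.
\end{equation}
The stopping rule gives $v_r(q_r)\ge t\Psi-C$.  Start with $p_r=q_r$ and use
the first inequality in \eqref{eq:step} repeatedly.  This produces points
$p_{j-1}\in S_{j-1}$ with $\dist(p_{j-1},p_j)\le e^{-R_j}$ and
$v_{j-1}(p_{j-1})\ge v_j(p_j)-1$.  Thus
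\[
 v(p_0)\ge t\Psi-C,\qquad \dist(p_0,p_j)\le ne^{-R_j}\quad(1\le j\le r).
\]

\smallskip
\textit{Step 3. The set $G$.}
Take a fixed chart whose small polydisc contains $p_r$.  Order the
coordinates so that $S_j=\{z_1=\cdots=z_{d_j}=0\}$, where $d_j=k_j-c_j$.
Consider the tori centred at the origin with
\[
 R_j/4\le s_i\le R_j/2\quad(d_{j-1}<i\le d_j),\qquad
 3/4\le|z_i|\le1\quad(i>d_r).
\]
The polydiscs that they bound lie in $\T_{1/5}$, where $v\le t\Psi+C$.  In
each variable, $|z_i(p_0)|$ is at most two thirds of the radius, so the
Poisson kernel at $p_0$ is bounded below.  Apply the Poisson inequality to
$v$ plus a potential of $\omega$.  It shows that the mean of $|v-t\Psi|$ on
each torus is at most $C$.

Let $G$ be the set of points of these tori at which $v\ge t\Psi-2C$.  It
contains at least half of each torus.  Therefore
\[
 \mu(G)\ge c\prod_{j=1}^rR_j^{d_j-d_{j-1}}=c\,e^{-\Psi}a,
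\]
which proves (1).  For (2), apply Lemma~\ref{lem:tube} to $w-s\Psi-C$,
using \eqref{eq:on-tube}.  When $r=0$, (2) follows from the bound on the
total mass.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Work on the resolution of Lemma~\ref{lem:H}.  Let $u$ be given by
Theorem~\ref{thm:sub}.  By \eqref{eq:comparison},
$\int_{\{\varphi<u\}}e^u\,d\mu\le\int_{\{\varphi<u\}}e^\varphi\,d\mu$.
Hence $\varphi\ge u\ge\psi-C$ almost everywhere, and therefore everywhere.

Conversely, fix $R_0\ge1$ and put
$A=\sup_Y(\varphi-\psi_{R_0})<+\infty$.  Apply
Proposition~\ref{prop:localize} with $v=w=\varphi-A$ and $s=t=1$.  We obtain
\[
 c\,e^Aa\le\int_Ge^\varphi\,d\mu=\MA(\varphi)(G)\le Ca .
\]
Thus $A\le C$ independently of $R_0$.  Let $R_0\to\infty$.
\end{proof}

\section{The singularity type of the flow}\label{sec:flow}

The maximal weak solution of \eqref{eq:flow} is the decreasing limit of the
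smooth flows $\varphi^j_t$ starting from smooth approximants
$\varphi_0^j\downarrow\varphi_0$.  If $\varphi_0$ is smooth off an analytic
set, then the solution is smooth off that set for $t>0$
\cite{GZ17,DNL17}.  By \cite[Proposition~1.15]{DGLb}, the function
$t\mapsto\varphi_t-n(t\log t-t)$ is concave and tends to $\varphi_0$ as
$t\downarrow0$.  The same holds for $\varphi^j_t$, so
\begin{equation}\label{eq:time}
 \dot\varphi^j_t\le(\varphi^j_t-\varphi^j_0)/t+n .
\end{equation}

Let $\varphi_0$ have analytic singularities, or SNC divisorial singularities
with real weights.  Let $p:Y\to X$ be a log resolution, with $Y$
projective, which we take to be the identity in the second case.  We assume
that $p$ is an isomorphism off the SNC divisor $D=\sum D_i$, and write
\[
 p^*(\omega_X+\ddc\varphi_0)=\sum m_i[D_i]+\theta_0,\qquad
 K_{Y/X}=\sum b_iD_i,
\]
with $m_i>0$ and $\theta_0$ smooth.  Let $\pi:Y\to V$ be as in
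Section~\ref{sec:prelim}, and let $N=\sum\eta_iD_i$ be effective and
$\pi$-exceptional.  Put $\Theta=K_{Y/X}+D-N$ and write
$\ddc\ell_\Theta=[\Theta]-\theta_1$.

\begin{proposition}\label{prop:flow}
Let $T>0$, and assume that:
\begin{enumerate}
\item $(Y,D-N,\pi)$ satisfies \textup{(H)};
\item $\theta_0,\theta_1\le C\pi^*\FS$, and the class of
$\theta_0+2T\theta_1$ contains an admissible form;
\item $m_i\ge2T(1+b_i-\eta_i)$ for all $i$.
\end{enumerate}
Then $\varphi_t=\varphi_0-2t\ell_\Theta+t\psi+O(1)$, uniformly for
$0<t\le T$.
\end{proposition}

\begin{proof}
Put $\phi_t=\varphi_t-\varphi_0+2t\ell_\Theta$ and
$\mu=e^{-2\ell_\Theta}p^*dV_X$.  This measure corresponds to $\Delta=D-N$.
Off $D$, the flow and its concavity read
\begin{equation}\label{eq:residual}
 (\theta_0+2t\theta_1+\ddc\phi_t)^n=e^{\dot\phi_t}\mu,\qquad
 \phi_s\ge\frac st\phi_t-nT\quad(0<s\le t\le T).
\end{equation}

\textit{Step 1. The lower bound.}
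Let $\omega'=\theta_0+2T\theta_1+\ddc g$ be admissible, and let $u$ be given
by Theorem~\ref{thm:sub} for the form $\omega'/T$.  By (3), the function
$U=\varphi_0-2T\ell_\Theta+g+Tu-C$ descends to an $\omega_X$-psh function.
If $C$ is large, then
\[
 (\omega_X+\ddc U)^n\ge e^{(U-\varphi_0)/T+n}dV_X
 \ge e^{(U-\varphi^j_0)/T+n}dV_X .
\]
By \eqref{eq:time}, $\varphi_T^j$ satisfies the reverse of the resulting
inequality.  The comparison principle gives $U\le\varphi^j_T$ for all $j$.
Hence $\phi_T\ge T\psi-C$, and \eqref{eq:residual} gives
$\phi_t\ge t\psi-C$ for $t\le T$.

\smallskip
\textit{Step 2. The residual potentials are quasi-psh.}
Let $\omega$ be a multiple of $\pi^*\FS$ that dominates
$\theta_0+2t\theta_1$ for $0\le t\le T$.  The generic Lelong number of
$\varphi_t$ along $D_i$ is at least $m_i-2t(1+b_i)$.  This is
\cite[Lemma~1.7]{DGLa} in the analytic case, and \cite[Lemma~3.2]{Qin} for
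real weights.  Thus $\phi_t$ is $\omega$-psh off the support of $N$.  Since
$V$ is normal and $\pi(N)$ has codimension at least two, $\phi_t$ is bounded
above and extends to an element of $\PSH(Y,\omega)$.  These functions are
bounded in $L^1$ on any ball disjoint from $D$, so their suprema are
uniformly bounded above.

\smallskip
\textit{Step 3. The upper bound.}
Fix $R_0\ge1$, and put
$A=\sup_{0<s\le T}\sup_Y(\phi_s-s\psi_{R_0})<+\infty$.  We may assume that
$A\ge1$.  Choose $t$ with $A_t:=\sup_Y(\phi_t-t\psi_{R_0})\ge A-1$, and apply
Proposition~\ref{prop:localize} to $\phi_t-A_t$.  With the charts adapted to
$D$, the resulting set $G$ avoids $D$.  On $G$ we have
$\phi_t\ge A+t\Psi-C$.  By \eqref{eq:residual}, also $\phi_s\ge s\Psi-C$ on
$G$ for $s\le t$.  Part (2) of that proposition, with $w=\phi_s-A$, gives
\[
 \int_Ge^{\dot\phi_s}\,d\mu\le\MA(\phi_s)(G)\le CA^na .
\]
Since $\phi_t=\int_0^t\dot\phi_s\,ds$, Jensen's inequality yields
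\[
 c\,e^{(A-C)/t}a\le\int_Ge^{\phi_t/t}\,d\mu
 \le\frac1t\int_0^t\!\int_Ge^{\dot\phi_s}\,d\mu\,ds\le CA^na .
\]
As $t\le T$, this bounds $A$ independently of $R_0$.  Let $R_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $X'\to X$ be the normalized blow-up of the ideal of $\varphi_0$, and let
$F$ be the Cartier divisor that this ideal defines on $X'$.  On $X'$ we have
$\omega_X+\ddc\varphi_0=m[F]+\theta_0$, with $m>0$ and $\theta_0$ smooth.
Take a log resolution $Y_0\to X'$ that is an isomorphism off $F$, and let
$D_0$ be the reduced preimage of $F$.  For small rational $\varepsilon>0$,
the pair $(Y_0,D_0-\varepsilon F)$ is klt, and $F$ is trivial over $X'$.  By
\cite[Theorem~1.2]{BCHM}, $(Y_0,D_0)$ therefore has a log canonical model
$(V,D_V)$ over $X'$; compare \cite{OX12}.  The pair $(V,D_V)$ is log
canonical, $D_V$ is the reduced preimage of $F$, and $K_V+D_V$ is ample over
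$X'$.

Let $\pi:Y\to V$ and $\Delta$ be given by Lemma~\ref{lem:H}; the
construction there does not alter the smooth open set $V\setminus D_V$.  Let
$D$ be the reduced preimage of $D_V$.  Then $N=D-\Delta$ is effective and
$\pi$-exceptional, and $\Theta$ is the pullback of $K_{V/X}+D_V$.  Thus
$\theta_0$ and $\theta_1$ are pullbacks of smooth forms on $V$.

Choose $0<\delta<1$ with $\theta_0\ge\delta\omega_X$.  For small
$\varepsilon>0$,
\[
 \{\theta_0\}=\bigl\{(1-\varepsilon)(\theta_0-\delta\omega_X)
 +\varepsilon(1-\delta)\omega_X\bigr\}
 +\bigl(\delta\{\omega_X\}-\varepsilon m\{F\}\bigr)
\]
is the sum of a semipositive class and a K\"ahler class on $X'$.  Since
$K_{V/X}+D_V$ is ample over $X'$, conditions (2) and (3) of
Proposition~\ref{prop:flow} hold for small $T$.
\end{proof}

\begin{corollary}\label{cor:Hirz}
Let $S$ be the negative section of the Hirzebruch surface $\mathbb F_e$, and
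let $F_1,\ldots,F_k$ be distinct fibres, with $1\le k<e$.  Suppose that
$\varphi_0\le-1$ and
$\omega_X+\ddc\varphi_0=a[S]+\sum b_i[F_i]$, with $a,b_i>0$.  Then, for
$0<t\le\frac12\min\{ea/k,b_1,\ldots,b_k\}$,
\[
 \varphi_t=\Bigl(a-\frac{2kt}e\Bigr)\log|s_S|
 +\sum_i(b_i-2t)\log|s_{F_i}|-2t\log(-\varphi_0)+O(1).
\]
\end{corollary}

\begin{proof}
Let $\pi$ contract $S$, and take $N=(1-k/e)S$.  Then
$\Theta=(k/e)S+\sum F_i$ is the pullback of an ample class, and
$\theta_0=0$.  The only proper strata are the $F_i$, and $\kappa(F_i)=2$.
Hence (H) holds, $L_1\simeq L_2\simeq-\varphi_0$, and the other $L_k$ are
bounded.  Apply Proposition~\ref{prop:flow}.
\end{proof}

In particular, the residual potentials in Qin's counterexamples are
unbounded along the whole negative section.

\section{Geometry at infinity}\label{sec:geometry}

We use two standard estimates on a complete manifold with Ricci curvature
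bounded below \cite{SC92}.  If $f\ge1$ and $\Delta f\le C_1$ on $B(p,4)$,
the weak Harnack inequality gives
\begin{equation}\label{eq:weak-harnack}
 \fint_{B(p,2)}\bigl(\log f-\log f(q)\bigr)_+\le C\qquad(q\in B(p,1)).
\end{equation}
If $\Delta f\ge-C_1$, the mean value inequality gives
\begin{equation}\label{eq:mean-value}
 \sup_{B(p,1)}f\le C+C\fint_{B(p,2)}f_+ .
\end{equation}
In this section $\Delta$ denotes the Laplacian.  The constants depend only
on $C_1$, the dimension and the Ricci bound.

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
\textit{Step 1. Completeness.}
For $\varepsilon>0$, there is a complete metric
$\omega_\varepsilon=\omega+\varepsilon\omega_Y+\ddc\varphi_\varepsilon$ on
$M$ with $\omega_\varepsilon^n=e^{\varphi_\varepsilon}\mu$.  It satisfies
$\operatorname{Ric}(\omega_\varepsilon)\ge-\omega_\varepsilon$.  As
$\varepsilon\downarrow0$, the potentials decrease to $\varphi$, smoothly on
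compact subsets of $M$ \cite{TY87,BG14}.

By Theorem~\ref{thm:main}, $-2n\log L_1-C\le\varphi_\varepsilon\le C$.
Since $\ddc L_1\le C\omega$, a function of the form
$f=L_1+C\varphi_\varepsilon+C'$ satisfies $f\simeq L_1$ and
$\Delta_{\omega_\varepsilon}f\le C$.  Apply \eqref{eq:weak-harnack} to it,
and then apply \eqref{eq:mean-value} to
$-\varphi_\varepsilon-2n\log L_1(p)$.  This gives
$-\varphi_\varepsilon\le2n\log L_1(p)+C$ on the unit
$\omega_\varepsilon$-ball about $p$.  Let $\varepsilon\to0$, and use the
upper bound in Theorem~\ref{thm:main}.  We get
\begin{equation}\label{eq:crude}
 \log L_1(q)\le2n\log L_1(p)+C\qquad\text{if }d_{\rm KE}(p,q)<1 .
\end{equation}
Since $L_1$ is proper on $M$, the metric is complete.  From now on, balls
and Laplacians refer to it.

\smallskip
\textit{Step 2. Proof of \textup{(1)}.}
Put $\operatorname{o}(p)=\varphi(p)-\inf_{B(p,1)}\varphi$ and
$H=\varphi(p)-\inf_{B(p,4)}\varphi$, so that
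$H\le4\sup_{B(p,3)}\operatorname{o}$.  Apply \eqref{eq:weak-harnack} to
\[
 f_k=L_k+C\Bigl(\varphi-\inf_{B(p,4)}\varphi\Bigr).
\]
The mean of $(\xi_k-\xi_k(p))_+$ on $B(p,2)$ is then at most
$C+\log(1+H)$.  Summing over $k$, and using Theorem~\ref{thm:main} and
\eqref{eq:mean-value}, we obtain
\begin{equation}\label{eq:self-improve}
 \operatorname{o}(p)\le C\log\Bigl(2+\sup_{B(p,3)}\operatorname{o}\Bigr).
\end{equation}
By \eqref{eq:crude}, there is $K>1$, independent of $p$, such that
$\operatorname{o}(q)K^{-d_{\rm KE}(p,q)}$ is bounded in $q$.  Choose $q$ at
which this function is at least half its supremum.  Then
$\operatorname{o}(p)\le2\operatorname{o}(q)$ and
$\sup_{B(q,3)}\operatorname{o}\le2K^3\operatorname{o}(q)$.  Inequality
\eqref{eq:self-improve} at $q$ gives $\operatorname{o}(q)\le C$.

Thus $\varphi$, and hence $\sum_k\xi_k$, has bounded oscillation on balls of
radius $4$.  It follows that $f_k\simeq L_k$.  By
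\eqref{eq:weak-harnack}, $\xi_k\ge\fint_{B(p,2)}\xi_k-C$ on $B(p,1)$ for
each $k$.  The bound on the sum gives the reverse inequalities.  So $\xi$
has bounded oscillation on unit balls, which proves (1).

\smallskip
\textit{Step 3. Proof of \textup{(2)}.}
As in \cite{GPSS}, we test a geodesic ball with an auxiliary
Monge--Amp\`ere potential.  Let $|\xi(p)-m|\le1$ and $E=B(p,1)$.  By (1),
$E$ lies in a cell $Q_m$ of fixed radius.  Put
$\sigma=\sup_B\gamma_B\lambda_B(E)$, and let $h$ be given by
Lemma~\ref{lem:cell}.  By Theorem~\ref{thm:main},
$\MA(h)\ge c\sigma^{-1/2}\MA(\varphi)$ on $E$.  The arithmetic--geometric
mean inequality for bounded psh functions gives
\[
 \Delta(h-\varphi)\ge c\,\sigma^{-1/2n}-n\qquad\text{weakly on }E .
\]
Take a cutoff $0\le\chi\le1$ supported in $E$, equal to one on $B(p,1/2)$,
with $|\Delta\chi|\le C$ \cite[Theorem~6.33]{CC96}.  Integrate the last
inequality against $\chi$.  Since $h-\varphi$ has bounded oscillation on
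$E$, volume doubling gives $\sigma\ge c$.

Hence some box satisfies both $\gamma_B\ge c$ and $\lambda_B(E)\ge c$.  By
\eqref{eq:sum}, at most $C$ boxes meeting $Q_m$ have $\gamma_B\ge c$.
There are therefore at most $C$ disjoint unit balls with centres in
$\{|\xi-m|\le1\}$, which proves (2).

\smallskip
\textit{Step 4. Proof of \textup{(3)}.}
The lower bound follows from (1).  For the upper bound, blow up inside $D$
until the ideals of all the $W_k$ are principal with SNC support.  In each
of finitely many polydisc charts, $L_k$ is then comparable to one plus a
nonnegative linear form in the $s_i$.  Starting from $p$, multiply all these
$s_i$ by a common decreasing factor until the path reaches a fixed compact
subset of $M$.  The image of this path under $\xi$ is covered by
$C\log L_1(p)+C$ unit balls.  By (2), the path is covered by
$C\log L_1(p)+C$ geodesic balls of radius $2$.  Since it is connected, this
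bounds the distance between its endpoints.
\end{proof}

\begin{remark}[Scope of the conclusions]
The results determine potentials and volume forms, and they estimate
distances at large scale.  They do not give pointwise asymptotics for the
metric tensor, or bounds on its curvature.  Theorem~\ref{thm:flow} concerns
an initial time interval, on which one birational model governs the flow.
We make no assertion about the times at which that model changes.
\end{remark}

\end{document}
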